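\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ms}{\operatorname{ms}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Optimistic Counterfactual Regret Minimization\\
with Horizon-Free, Polylogarithmic Local Regret}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counterfactual regret minimization (CFR) runs a separate learner at every decision point of an extensive-form game. Farina, Kroer, Brown and Sandholm showed that optimistic local learners make it converge at rate $O(T^{-3/4})$ in two-player zero-sum games. We give a closed-form local learner under which, in every $P$-player general-sum game with $N$ sequences, \emph{every} counterfactual regret is $O(\sqrt P\log^2 N)$ at all times. The regret of a player with $|\cV|$ reduced pure strategies is $O(\sqrt P\log N\log|\cV|)$. Neither bound depends on the number of iterations $T$, and neither has a factor for the depth of the tree. CFR therefore approaches Nash equilibrium in zero-sum games, and coarse correlated equilibrium in general, at rate $O(1/T)$, with a constant within a factor $O(\log N)$ of that of the best known kernelized methods. A second choice of stepsizes gives a bound for poker-like games that is only logarithmic in the number of deals.
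\end{abstract}

\section{Introduction}

\emph{Counterfactual regret minimization} (CFR)~\citep{Zinkevich07} reduces learning in an extensive-form game (EFG) to many small learning problems, one per decision point. Its classical convergence rate is $O(T^{-1/2})$. \citet{Farina19Stable} improved this to $O(T^{-3/4})$ for two-player zero-sum games, using optimistic local learners whose stepsizes are tuned to $T$ and shrink geometrically down the tree. Later, a clairvoyant form of CFR with inner fixed-point iterations reached $O(\log T/T)$~\citep{Farina23}, and \citet{Zhang25} proved constant regret for a form of CFR in zero-sum games that have a fully mixed equilibrium.

Methods that regularize a player's whole strategy space have stronger guarantees. Dilated regularizers give rate $O(1/T)$ in zero-sum games~\citep{Farina19Dilated}. With the dilated entropy, or equivalently with kernelized multiplicative weights, the constant is $O(\log|\cV|)$, where $|\cV|$ is the number of reduced pure strategies~\citep{Farina22Kernel,Fan24}. Horizon-free regret in general-sum games was obtained recently~\citep{Liu26,Abbadi26,Soleymani26,HaLuo26}, and the kernelized algorithm of \citet{HaLuo26} has regret $O(\sqrt P\log|\cV|)$ in $P$-player EFGs. These results do not bound counterfactual regrets. Treating every decision point as a player would be costly, because all four bounds grow at least as the square root of the number of players.

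In this paper we show that CFR gives up at most a logarithmic factor against these bounds. We keep the standard counterfactual losses, simultaneous updates and one tree traversal per iteration, and change only the local learner. Let $N$ be the total number of sequences. In every game with perfect recall and losses in $[0,1]$, and for every $T$, we prove (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}) that
\[
 \text{each counterfactual regret is } O(\sqrt P\log^2 N),\qquad
 \text{player $i$'s regret is } O(\sqrt P\log N\log|\cV_i|).
\]
All decision points use the same constant stepsize, which does not depend on the payoffs. In two-player zero-sum games the saddle-point gap is thus $O(\log N\log(|\cV_1||\cV_2|)/T)$. If stepsizes are instead scaled by chance probabilities, then in games with public actions the number of deals enters only through $\log N$, whereas $\log|\cV_i|$ is at least linear in the number of private hands. To our knowledge, these are the first bounds on counterfactual regret that are both independent of $T$ and polylogarithmic in the size of the game.

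The usual analysis of optimism~\citep{Syrgkanis15} cancels one learner's prediction errors against the movement of the others. In CFR the weights do not match: a decision point's movement is credited with the comparator's probability of reaching it, but it disturbs other learners according to the actual, time-varying probability. We instead show that each learner pays for its own prediction errors, up to a remainder. The remainder is at most $N^{-C}$ times the total activity in the tree, for a large constant $C$, and that activity has a sum over all time that is polynomial in $N$. The main step is an estimate for counterfactual regrets at \emph{complex} strategies that is free of the depth and size of the tree.

Several ingredients come from earlier work. The multiplicative optimistic correction, and the use of a nonnegative potential with a reciprocal tail, are due to \citet{Soleymani26}; slowing down a learner whose regret is negative is the principle of cautious optimism~\citep{Soleymani25}. Integrating exponential weights over the stepsize is the device behind Squint~\citep{Koolen15}. High-order smoothness of self-play was discovered by \citet{Daskalakis21} and sharpened by \citet{Ha26}. \citet{Dagan26} expand optimistic Hedge in a complex stepsize, and \citet{Gelfreich24} combine a complex parameter with interpolation and the maximum principle for near-identity maps. In \citep{Daskalakis21,Ha26} the order of smoothness used grows with $T$; here it is $O(\log N)$.

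\textbf{Notation}. Logarithms are natural unless a base is shown. Products, quotients, moduli and scalar functions of vectors are taken coordinatewise. A maximum over the empty set is $0$.

\section{Extensive-Form Games and Their Strategy Spaces}

We consider a finite game tree with $P$ players, chance moves and perfect recall. The decision points (information sets) of player $i$ form the set $\cJ_i$, and $\cJ=\bigcup_i\cJ_i$. Decision point $j$ has a set $A_j$ of $n_j\ge2$ actions; points with a single action can be deleted. We put $N=\sum_{j\in\cJ}n_j\ge 2$, so that $|\cJ|\le N/2$. We write $D_i$ for the largest number of decisions of player $i$ on a path of the tree, and $D=\sum_iD_i$.

A \emph{sequence} of player $i$ is either the empty sequence $\varnothing_i$ or a pair $ja$ with $j\in\cJ_i$ and $a\in A_j$. By perfect recall, each $j\in\cJ_i$ has a unique last preceding sequence $p_j$ of player $i$. Let $\cC_\sigma=\{j:p_j=\sigma\}$. A leaf $z$ has a chance probability $\omega(z)$ and, for each player $i$, a last sequence $\sigma_i(z)$ and a loss $u_i(z)\in[0,1]$.

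\subsection{Sequence Form}

A profile $\hat x$ assigns a distribution $\hat x_j$ on $A_j$ to each $j\in\cJ$. Its sequence form is given by $x^\triangle_{\varnothing_i}=1$ and $x^\triangle_{ja}=x^\triangle_{p_j}\hat x_{ja}$, and $x_i^\triangle$ is the part belonging to player $i$. The reduced pure strategies of player $i$ are the $0/1$ vectors of this form; they make up the set $\cV_i$. The expected loss of player $i$ is $\langle\ell_i^\triangle,x_i^\triangle\rangle$, where for each sequence $\sigma$ of that player
\[
 \ell^\triangle_\sigma=\sum_{z:\,\sigma_i(z)=\sigma}\omega(z)\,u_i(z)\prod_{i'\ne i}x^\triangle_{\sigma_{i'}(z)} .
\]

\subsection{Relationship with Equilibria}\label{sec:eq}

When profiles $\hat x^1,\dots,\hat x^T$ are played, the regret of player $i$ is
\[
 R_i^T=\max_{\tilde x\in\cV_i}\sum_{t=1}^T\langle\ell_i^{\triangle,t},x_i^{\triangle,t}-\tilde x\rangle .
\]
By definition, the uniform mixture of the $T$ profiles is a coarse correlated equilibrium up to error $\max_iR_i^T/T$. If $P=2$ and $u_1+u_2$ is constant (the zero-sum case), the average sequence-form strategies have saddle-point gap $(R_1^T+R_2^T)/T$.

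\section{Mixture-Weight Regret Minimizers}\label{sec:local}

Our local learner averages exponential weights over a range of stepsizes. Let
\[
 f(\theta)=\int_0^1e^{s\theta}\,ds,\qquad
 \phi(\theta)=f'(\theta)=\frac{(\theta-1)e^\theta+1}{\theta^2},\qquad
 g(\theta)=\frac{\phi'(\theta)}{\phi(\theta)},
\]
with $\phi(0)=1/2$.

\begin{definition}[Mixture-weight regret minimizer]\label{def:mw}
The parameters are a stepsize $\eta\in(0,1/6]$, a scale $c>0$ and a fully mixed prior $\nu$ on the actions. Start from $\theta^0=r^0=0$. At time $t\ge1$, play
\[
 \hat x^t_a\ \propto\ W_a^t\,(1+2\eta r_a^{t-1}),\qquad\text{where } W_a^t=\nu_a\,\phi(\theta_a^{t-1}).
\]
On observing a loss vector $\hat\ell^t$ with entries in $[0,c]$, set
\[
 r_a^t=\frac{\langle\hat\ell^t,\hat x^t\rangle-\hat\ell_a^t}{c},\qquad \theta^t=\theta^{t-1}+\eta r^t .
\]
\end{definition}

Note that $|r_a^t|\le1-\hat x_a^t\le1$, and that the regret against action $a$ up to time $T$ is $c\,\theta_a^T/\eta$. The following elementary facts are proved in Appendix~\ref{app:f}.

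\begin{lemma}\label{lem:f}
For every real $\theta$:
\begin{enumerate}[label=(\alph*),nosep]
\item $f(\theta)\ge e^{\theta/2}$ and $0<\phi(\theta)\le f(\theta)$. A real shift of $\theta$ by $\delta$ changes $f$ and $\phi$ by a factor of at most $e^{|\delta|}$.
\item $f(\theta+\delta)\le f(\theta)+\phi(\theta)(\delta+\delta^2)$ for real $|\delta|\le1$.
\item $0<g(\theta)\le1$ and $g(\theta)^2\le16\,\phi(\theta)$.
\item For complex $|\delta|\le1/4$, the principal value of $\log(\phi(\theta+\delta)/\phi(\theta))$ is holomorphic in $\delta$ and has modulus at most $2g(\theta)|\delta|$.
\end{enumerate}
\end{lemma}

We track the potential $\Psi^t$, the dissipation $E^t$ and the misprediction $Y^t$, defined by
\[
 \Psi^t=\sum_a\nu_af(\theta_a^t),\qquad
 E^t=\sum_aW_a^t(r_a^t)^2,\qquad
 Y^t=2\sum_aW_a^tr_a^t(r_a^t-r_a^{t-1}).
\]
Thus $\Psi^0=1$. We write $\Psi^t_{-a}$ for the potential with the term of action $a$ left out.

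\begin{lemma}\label{lem:pot}
For every loss sequence, every $t\ge1$ and every action $a$,
\[
 \Psi^t-\Psi^{t-1}\le\eta^2(Y^t-E^t)\qquad\text{and}\qquad E^t\le3\Psi^{t-1}_{-a}.
\]
\end{lemma}
\begin{proof}
Since $\langle\hat x^t,r^t\rangle=0$, we have $\sum_bW_b^tr_b^t=-2\eta\sum_bW_b^tr_b^tr_b^{t-1}$. Lemma~\ref{lem:f}(b) then gives
\[
 \Psi^t-\Psi^{t-1}\le\eta^2\sum_bW_b^t\big((r_b^t)^2-2r_b^tr_b^{t-1}\big)=\eta^2(Y^t-E^t).
\]
Next, $W_a^t(r_a^t)^2\le W_a^t(1-\hat x_a^t)\le\frac{1+2\eta}{1-2\eta}\sum_{b\ne a}W_b^t\le2\sum_{b\ne a}W_b^t$. Hence $E^t\le3\sum_{b\ne a}W^t_b$, and $\phi\le f$ finishes the proof.
\end{proof}

\section{Decomposing Regret over the Tree}\label{sec:cfr}

The counterfactual losses and values of a profile are defined from the leaves upward by
\begin{equation}\label{eq:cf}
 \hat\ell_{ja}=\ell^\triangle_{ja}+\sum_{j'\in\cC_{ja}}V_{j'},\qquad V_j=\sum_{a\in A_j}\hat x_{ja}\hat\ell_{ja}.
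\end{equation}
CFR places one regret minimizer at each $j$ and feeds it the vector $\hat\ell_j^t$. The \emph{counterfactual regret} against action $a$ is $\hat R^T_{ja}=\sum_{t\le T}(V_j^t-\hat\ell_{ja}^t)$. The next identity is the standard decomposition~\citep{Zinkevich07,Farina19Laminar}.

\begin{lemma}\label{lem:dec}
$\displaystyle R_i^T=\max_{\tilde x\in\cV_i}\sum_{j\in\cJ_i}\sum_{a\in A_j}\tilde x_{ja}\hat R^T_{ja}$.
\end{lemma}
\begin{proof}
By \eqref{eq:cf} and $\sum_a\tilde x_{ja}=\tilde x_{p_j}$, every $V_j$ with $p_j\ne\varnothing_i$ cancels in the sum
\[
 \sum_{j\in\cJ_i,\,a}\tilde x_{ja}(V_j-\hat\ell_{ja})=\sum_{j\in\cC_{\varnothing_i}}V_j-\sum_{j\in\cJ_i,\,a}\tilde x_{ja}\ell^\triangle_{ja}=\langle\ell_i^\triangle,x_i^\triangle-\tilde x\rangle .
\]
Now sum over time.
\end{proof}

To make local bounds add up to $\log|\cV_i|$, we count pure strategies. Let $K_{ja}=\prod_{j'\in\cC_{ja}}K_{j'}$ and $K_j=\sum_aK_{ja}$, so that $|\cV_i|=\prod_{j\in\cC_{\varnothing_i}}K_j$. The \emph{counting prior} is
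\[
 \nu_{ja}=\Big(1-\frac1N\Big)\frac{K_{ja}}{K_j}+\frac1{Nn_j}.
\]

\begin{lemma}\label{lem:prior}
The counting prior satisfies $\nu_{ja}\ge N^{-2}$, and $\sum_{j\in\cJ_i,\,a}\tilde x_{ja}\log(1/\nu_{ja})\le1+\log|\cV_i|$ for all $\tilde x\in\cV_i$.
\end{lemma}
\begin{proof}
The first claim holds because $n_j\le N$. The product of $K_{ja}/K_j$ over the pairs with $\tilde x_{ja}=1$ telescopes to $1/|\cV_i|$. There are at most $N/2$ such pairs, and $-\log(1-1/N)\le2/N$.
\end{proof}

\section{Horizon-Free Counterfactual Regret Minimization}

Our algorithm is CFR with a mixture-weight regret minimizer at every decision point of every player. We will prove that $\theta^T_{ja}\le3\log(1/\nu_{ja})$ for all $j$, $a$ and $T$. From now on, the quantities of Section~\ref{sec:local} carry a subscript $j$, and $r^t,\theta^t\in\bbR^N$ collect them over the whole game.

\subsection{Choice of Stepsizes and Scales}\label{sec:par}

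The priors may be any distributions with $\nu_{ja}\ge N^{-2}$. For the scales we allow two configurations.
\begin{itemize}[nosep,leftmargin=3em]
\item[(U)] \emph{Uniform.} All $c_j=1$, and $\Gamma=\sqrt P$.
\item[(W)] \emph{Weighted.} Each $c_j>0$ is any number such that $j$ is reached with probability at most $c_j$ under every profile, and $\Gamma=\sqrt D$.
\end{itemize}
In both cases $\hat\ell_{ja}\in[0,c_j]$. Indeed, $\hat\ell_{ja}$ is the expected loss on the event that $j$ is reached, when the owner of $j$ plays toward $j$ and then chooses $a$. We set
\begin{equation}\label{eq:eta}
 m=\lceil6\log_2N\rceil,\qquad L=20m,\qquad \eta=\frac1{1200\,\Gamma L}.
\end{equation}
An iteration consists of one evaluation of \eqref{eq:cf} and $O(N)$ further operations.

\subsection{Stability of Counterfactual Regrets}

Parametrize profiles by logits: $\hat x(y)_{ja}=e^{y_{ja}}/\sum_be^{y_{jb}}$. Let $G(y)$ be the vector of normalized instantaneous regrets $(V_j-\hat\ell_{ja})/c_j$ of the profile $\hat x(y)$. The quantities in \eqref{eq:cf} are polynomials in $\hat x$, so $G$ is holomorphic wherever the denominators of $\hat x(y)$ do not vanish. We show that it is bounded on a complex ball of radius $\Omega(1/\Gamma)$ in a suitable norm.

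Fix $\bar y\in\bbR^N$, let $\bar x=\hat x(\bar y)$, and let $\E_j$ denote the average over $a\sim\bar x_j$. For a nonnegative array $w=(w_j)_{j\in\cJ}$, define
\[
 S_j(w)=w_j+\E_j\Big[\max_{j'\in\cC_{ja}}S_{j'}(w)\Big].
\]
This is the expected sum of $w$ along a path from $j$ on which actions are drawn from $\bar x$ and the next decision point is chosen adversarially. So for $j\in\cJ_i$, the function $S_j$ is a maximum of linear functions whose coefficients are nonnegative and sum to at most $D_i$. For $v\in\bbC^N$ let $\ms(v)_j=\E_j|v_{ja}|^2$, and define
\[
 \|v\|_{\bar y}=\max\Big\{\|v\|_\infty,\ \max_{j\in\cJ}\sqrt{S_j(\ms(v))}\Big\}\ \text{ in case (U)},\qquad
 \|v\|_{\bar y}=\|v\|_\infty\ \text{ in case (W)}.
\]
In both cases this is a norm, it is monotone in $|v|$, and $\|v\|_\infty\le\|v\|_{\bar y}\le\sqrt N\|v\|_\infty$.

The first lemma is a discrete relative of the reverse H\"older inequality for exponentials of BMO martingales~\citep{Kazamaki94}.

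\begin{lemma}\label{lem:bellman}
Let $\hat x_{ja}=\bar x_{ja}(1+\xi_{ja})$, where $\xi\in\bbC^N$ and $\E_j\xi_{ja}=0$ for all $j$. Put $w=\ms(\xi)$, and let $\beta$ be a nonnegative array such that $S_j(w+\beta)\le3/16$ for all $j$. Define
\[
 B_j=\beta_j+\sum_{a\in A_j}|\hat x_{ja}|\,\max\Big\{1,\max_{j'\in\cC_{ja}}B_{j'}\Big\}.
\]
Then $B_j\le1+2S_j(w+\beta)$ for all $j$.
\end{lemma}
\begin{proof}
Let $\psi(s)=1+2s-2s^2$. On $[0,3/16]$ we have $1\le\psi\le3/2$ and $5/4\le\psi'\le2$. We prove $B_j\le\psi(S_j(w+\beta))$ by induction from the leaves. Let $s_a=\max_{j'\in\cC_{ja}}S_{j'}(w+\beta)$, and let $\bar s$ and $\varsigma^2$ be the mean and variance of $s_a$ under $\E_j$. The induction hypothesis and the inequality $|1+\xi|\le1+\Re\xi+|\xi|^2/2$ give
\[
 B_j\le\beta_j+\E_j\big[(1+\Re\xi_{ja}+\tfrac12|\xi_{ja}|^2)\,\psi(s_a)\big].
\]
Here $\E_j\psi(s_a)=\psi(\bar s)-2\varsigma^2$. Since $\xi_j$ has mean zero, Cauchy--Schwarz gives
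\[
 \E_j[\Re\xi_{ja}\,\psi(s_a)]=\E_j[\Re\xi_{ja}\,(\psi(s_a)-\psi(\bar s))]\le2\varsigma\sqrt{w_j}\le2\varsigma^2+w_j/2 .
\]
The last term of the expectation is at most $3w_j/4$. Therefore
\[
 B_j\le\psi(\bar s)+\beta_j+\tfrac54w_j\le\psi(\bar s+w_j+\beta_j)=\psi(S_j(w+\beta)).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:G}
Fix $\bar y\in\bbR^N$ and write $\|\cdot\|=\|\cdot\|_{\bar y}$.
\begin{enumerate}[label=(\alph*),nosep]
\item On the complex ball $\|y-\bar y\|\le1/(10\Gamma)$, the map $G$ is holomorphic and $\|G(y)\|\le3$.
\item On the complex ball $\|y-\bar y\|\le1/(20\Gamma)$, the map $G$ is $60\Gamma$-Lipschitz.
\item If $y$ is real and $\|y-\bar y\|\le1/(10\Gamma)$, then $\|v\|_y\le2\|v\|$ for all $v\in\bbC^N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h=y-\bar y$ satisfy $\|h\|\le1/(10\Gamma)$. Then $|e^{h}-1|\le1.06|h|$ coordinatewise, so $|\E_je^{h_{ja}}|\ge0.89$ and $G$ is holomorphic near $y$. We have $\hat x:=\hat x(y)=\bar x(1+\xi)$ with $\xi_{ja}=e^{h_{ja}}/\E_j[e^{h_{jb}}]-1$, which has mean zero. Moreover,
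\[
 w_j:=\ms(\xi)_j\le\frac{\E_j|e^{h_{ja}}-1|^2}{0.89^2}\le\tfrac32\ms(h)_j .
\]
Put $\kappa_i=\max_{j\in\cJ_i}S_j(w)$. Then $\kappa_i\le0.015/P$ in case (U), and $\kappa_i\le0.015\,D_i/D$ in case (W). In both cases $\sum_i\kappa_i\le0.015$.

\emph{Step 1: each coordinate of $G(y)$ is bounded.} For a nonnegative vector $b$ on the sequences of player $i$, define
\[
 q_j(b)=\max_a\Big(b_{ja}+\sum_{j'\in\cC_{ja}}q_{j'}(b)\Big),\qquad
 \tilde q_j(b)=\sum_a|\hat x_{ja}|\Big(b_{ja}+\sum_{j'\in\cC_{ja}}\tilde q_{j'}(b)\Big).
\]
With $B_j$ as in Lemma~\ref{lem:bellman} for $\beta=0$, induction from the leaves gives $\tilde q_j(b)\le B_jq_j(b)\le(1+2\kappa_i)q_j(b)$. Summing over $j\in\cC_{\varnothing_i}$ yields
\begin{equation}\label{eq:dom}
 \langle|x_i^\triangle|,b\rangle\le(1+2\kappa_i)\max_{\tilde x\in\cV_i}\langle\tilde x,b\rangle .
\end{equation}
Now take $b=|\ell_i^\triangle|$ and $j\in\cJ_i$. Then
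\[
 q_j(b)\le\sum_z\omega(z)\prod_{i'\ne i}|x^\triangle_{\sigma_{i'}(z)}|,
\]
where $z$ ranges over the leaves below $j$ that are consistent with a suitable pure strategy of player $i$ that plays toward $j$. Use \eqref{eq:dom} to replace the other players by pure strategies, one at a time. The sum that remains is the probability of reaching $j$ under a pure profile, so $q_j(b)\le c_j\prod_{i'\ne i}(1+2\kappa_{i'})$. Hence $M_j:=(1+2\kappa_i)q_j(b)\le e^{0.03}c_j\le1.04\,c_j$. Since $|V_j|\le\tilde q_j(b)$, we also have
\begin{equation}\label{eq:M}
 |V_j|\le M_j,\qquad |\ell^\triangle_{ja}|+\sum_{j'\in\cC_{ja}}M_{j'}\le M_j .
\end{equation}
In particular $|\hat\ell_{ja}|\le M_j$ and $\|G(y)\|_\infty\le2.08$. This proves (a) in case (W).

\emph{Step 2: the path sums in case (U).} Let $r=G(y)$, so that $r_{ja}=V_j-\hat\ell_{ja}$, and let $\rho=\ms(r)$. From $\sum_a\hat x_{ja}r_{ja}=0$ we get $|\E_jr_{ja}|=|\E_j[\xi_{ja}r_{ja}]|\le\sqrt{w_j\rho_j}$. Thus
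\[
 \rho_j=\E_j|\hat\ell_{ja}|^2-|V_j|^2+2\Re\big(\overline{V_j}\,\E_jr_{ja}\big)
 \le\E_j|\hat\ell_{ja}|^2-|V_j|^2+\tfrac12\rho_j+2M_j^2w_j ,
\]
and so
\begin{equation}\label{eq:rho}
 \rho_j\le2\big(\E_j|\hat\ell_{ja}|^2-|V_j|^2\big)+5w_j .
\end{equation}
Let $F_j=M_j^2-|V_j|^2$. For $j'\in\cC_{ja}$, \eqref{eq:cf} and \eqref{eq:M} give $|\hat\ell_{ja}-V_{j'}|\le M_j-M_{j'}$ and $|\hat\ell_{ja}|+|V_{j'}|\le M_j+M_{j'}$. Hence $|\hat\ell_{ja}|^2-|V_{j'}|^2\le M_j^2-M_{j'}^2$, which means that
\begin{equation}\label{eq:F}
 \max_{j'\in\cC_{ja}}F_{j'}\le M_j^2-|\hat\ell_{ja}|^2 .
\end{equation}
This also holds when $\cC_{ja}$ is empty. We claim that $S_j(\rho)\le2F_j+5S_j(w)$. If the claim holds below $j$, then \eqref{eq:rho} and \eqref{eq:F} give
\[
 S_j(\rho)\le2\big(\E_j|\hat\ell_{ja}|^2-|V_j|^2\big)+2\big(M_j^2-\E_j|\hat\ell_{ja}|^2\big)+5S_j(w)=2F_j+5S_j(w).
\]
So $S_j(\rho)\le2(1.04)^2+0.075<9$ for all $j$, which completes (a).

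\emph{Step 3: parts (b) and (c).} By (a) and Cauchy's estimate on discs of radius $1/(20\Gamma)$, the derivative of $G$ has operator norm at most $60\Gamma$ on the smaller ball. That ball is convex, so (b) follows.

Part (c) is trivial in case (W). In case (U), let $\|v\|=1$ and $\beta=\ms(v)/8$, so that $S_j(w+\beta)\le0.015+1/8\le3/16$. Write $S'$ and $\ms'$ for $S$ and $\ms$ with $\hat x$ in place of $\bar x$. As $\hat x$ is now a real profile, the numbers in Lemma~\ref{lem:bellman} are $B_j=1+S'_j(\beta)$. Therefore $S'_j(\beta)\le3/8$, that is, $S'_j(\ms(v))\le3$. Finally $\hat x\le e^{0.2}\bar x\le\frac43\bar x$, so $S'_j(\ms'(v))\le4$.
\end{proof}

\subsection{Predictability of Counterfactual Regrets}

The algorithm plays $\hat x(y^t)$ with $y^t=\log(W^t(1+2\eta r^{t-1}))$, and $r^t=G(y^t)$. Write $\|\cdot\|_t=\|\cdot\|_{y^t}$. We measure the \emph{activity} at time $t$ by
\[
 \mu^t=\alpha^t+d^t,\qquad\text{where }\alpha^t=\|g(\theta^{t-1})\,r^t\|_t\ \text{ and }\ d^t=\|r^t-r^{t-1}\|_t .
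\]
By Lemmas~\ref{lem:f}(c) and~\ref{lem:G}(a), we have $\alpha^t\le3$ for all $t$, and $d^1\le3$.

For the analysis, we restart the dynamics at a time $\tau\ge1$ with a complex speed $\lambda$. Set $r_{-1}=r^{\tau-1}$, and for $s=0,\dots,L$ define $r_s=G(y_s)$, where
\begin{equation}\label{eq:aux}
 y_s=y^\tau+\log\frac{\phi\big(\theta^{\tau-1}+\lambda\eta\sum_{0\le k<s}r_k\big)}{\phi(\theta^{\tau-1})}
 +\log\Big(1+\frac{2\lambda\eta\,(r_{s-1}-r^{\tau-1})}{1+2\eta r^{\tau-1}}\Big).
\end{equation}
At $\lambda=1$ we recover the true iterates, $y_s=y^{\tau+s}$ and $r_s=r^{\tau+s}$. At $\lambda=0$ we have $r_s=r^\tau$ for all $s\ge0$.

\begin{lemma}\label{lem:window}
For every $\tau\ge1$ and $0\le s\le L$, the function $r_s(\lambda)$ is holomorphic on $|\lambda|\le2$ and satisfies $\|r_s(\lambda)-r^\tau\|_\tau\le\mu^\tau$ there. Furthermore, for every $T$,
\begin{equation}\label{eq:act}
 \sum_{t=1}^T(\mu^t)^2\le36+64N^3\sum_{t=1}^T\sum_{j\in\cJ}E_j^t .
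\end{equation}
\end{lemma}
\begin{proof}
Suppose first that $\mu^\tau\le6$. We prove by induction on $s$ that $r_s$ is holomorphic and
\begin{equation}\label{eq:ind}
 \|y_s-y^\tau\|_\tau\le(8s+12)\eta\mu^\tau,\qquad \|r_s-r^\tau\|_\tau\le\mu^\tau,\qquad \|r_s\|_\tau\le3 .
\end{equation}
This is clear for $s=0$. Let $s\ge1$.

The shift inside $\phi$ in \eqref{eq:aux} has modulus at most $6\eta L\le1/4$. By Lemma~\ref{lem:f}(d) and the monotonicity of the norm, the first logarithm has norm at most
\[
 4\eta\sum_{0\le k<s}\|g(\theta^{\tau-1})r_k\|_\tau\le4\eta s(\alpha^\tau+\mu^\tau)\le8s\eta\mu^\tau .
\]
The fraction in the second logarithm has modulus at most $5\eta|r_{s-1}-r^{\tau-1}|\le20\eta\le1/6$. Since $|\log(1+z)|\le\frac65|z|$ for $|z|\le1/6$, that logarithm has norm at most $6\eta(\mu^\tau+d^\tau)\le12\eta\mu^\tau$. This gives the first bound in \eqref{eq:ind}. Its right side is at most $9L\eta\mu^\tau\le54L\eta<1/(20\Gamma)$. So Lemma~\ref{lem:G} applies, and yields holomorphy, $\|r_s\|_\tau\le3$ and $\|r_s-r^\tau\|_\tau\le540\,\Gamma L\eta\mu^\tau\le\mu^\tau$.

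Taking $s=1$ and $\lambda=1$, and using parts (b) and (c) of Lemma~\ref{lem:G}, we find
\[
 d^{\tau+1}\le2\cdot60\Gamma\cdot20\eta\mu^\tau\le\mu^\tau/2 .
\]
Hence $\mu^{\tau+1}\le6$. As $\mu^1\le6$, our supposition holds for every $\tau$.

The last display also gives $(d^{t+1})^2\le\frac12((\alpha^t)^2+(d^t)^2)$. Summing, $\sum_{t\le T}(d^t)^2\le18+\sum_{t\le T}(\alpha^t)^2$, and therefore $\sum_{t\le T}(\mu^t)^2\le36+4\sum_{t\le T}(\alpha^t)^2$. By Lemma~\ref{lem:f}(c) and $\nu_{ja}\ge N^{-2}$,
\[
 (\alpha^t)^2\le N\max_{j,a}g(\theta_{ja}^{t-1})^2(r_{ja}^t)^2\le16N^3\sum_jE_j^t .
\]
This proves \eqref{eq:act}.
\end{proof}

We next express a one-step change through nearby values, with small coefficients. The following Bernstein-type formula is proved in Appendix~\ref{app:interp}.

\begin{lemma}\label{lem:interp}
There are real numbers $\gamma_s$, indexed by the integers $|s|\le9m$, such that $\sum_s|\gamma_s|\le0.35$ and $Q(0)-Q(-1)=\sum_s\gamma_sQ(s)$ for every polynomial $Q$ of degree at most $2m$.
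\end{lemma}

The regrets obey this formula almost exactly, and the error is proportional to the activity.

\begin{lemma}\label{lem:err}
For $t>11m$, the vector $\varepsilon^t=r^t-r^{t-1}-\sum_s\gamma_sr^{t+s}$ satisfies $\|\varepsilon^t\|_\infty\le2\cdot4^{-m}\mu^{t-11m}$.
\end{lemma}
\begin{proof}
Use \eqref{eq:aux} with $\tau=t-11m$. Call a family $(v_s(\lambda))_{0\le s\le L}$ of holomorphic functions \emph{regular to order $k$} if, for each $l\le k$, the coefficient of $\lambda^l$ in $v_s$ agrees for all $s\ge l$ with a polynomial in $s$ of degree at most $l$.

Regularity to order $k$ is preserved by composition with a fixed holomorphic map. Indeed, the constant term does not depend on $s$, so the coefficient of $\lambda^l$ in the composition is a fixed linear combination of products of coefficients whose orders add up to $l$.

The family $(r_s)$ is regular to order $0$. Suppose it is regular to order $k-1$. Then $\lambda\sum_{0\le s'<s}r_{s'}$ and $\lambda(r_{s-1}-r^{\tau-1})$ are regular to order $k$, because multiplication by $\lambda$ raises the order by one, summation raises the degree by at most one, and the shift delays the starting index by one. By \eqref{eq:aux}, the families $(y_s)$ and $(r_s)$ are regular to order $k$. Thus $(r_s)$ is regular to every order.

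Now let $\varepsilon(\lambda)=r_{11m}-r_{11m-1}-\sum_s\gamma_sr_{11m+s}$, so that $\varepsilon(1)=\varepsilon^t$. All the indices lie in $[2m,L]$. By Lemma~\ref{lem:interp}, the coefficients of $\lambda^0,\dots,\lambda^{2m}$ in $\varepsilon(\lambda)$ vanish. Since $\sum_s\gamma_s=0$, we may subtract $r^\tau$ from every term, and Lemma~\ref{lem:window} gives $\|\varepsilon(\lambda)\|_\infty\le2.35\,\mu^\tau$ on $|\lambda|\le2$. The Schwarz lemma, applied to each coordinate, yields $\|\varepsilon(1)\|_\infty\le2.35\cdot2^{-2m-1}\mu^\tau$.
\end{proof}

\subsection{Proof of Correctness}

We now combine the potential inequality of Lemma~\ref{lem:pot} with Lemmas~\ref{lem:window} and~\ref{lem:err}.

\begin{theorem}\label{thm:main}
Consider any finite $P$-player extensive-form game with perfect recall and losses in $[0,1]$. Suppose every player runs CFR with mixture-weight regret minimizers, with parameters chosen as in Section~\ref{sec:par}. Then for every $T\ge1$, every $j\in\cJ$ and every $a\in A_j$,
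\[
 \hat R^T_{ja}\ \le\ \frac{3c_j}{\eta}\log\frac1{\nu_{ja}}\ =\ O\Big(\Gamma\,c_j\,\log N\,\log\frac1{\nu_{ja}}\Big),
\]
where the implied constant is absolute.
\end{theorem}
\begin{proof}
We show by induction on $T$ that $\Psi_j^T\le2$ for all $j$, and obtain the bound along the way. We have $\Psi^0_j=1$. Let $T\ge1$, assume $\Psi_j^t\le2$ for all $j$ and all $t<T$, and put $Z=\sum_{t\le T}\sum_jE_j^t$. The iterates are defined for all times, so we may refer to times after $T$.

Fix $j$ and $a\in A_j$. Each coordinate of $\theta$ moves by at most $\eta$ per step, and $e^{\eta(L+1)}\le1.01$. So Lemmas~\ref{lem:f}(a) and~\ref{lem:pot} show that, whenever $|t-t'|\le L$,
\begin{equation}\label{eq:slow}
 W_j^t\le1.01\,W_j^{t'}\quad(t,t'\ge1),\qquad E_j^{t'}\le6\,\Psi^t_{j,-a}\quad(t\ge0,\ t'\ge1).
\end{equation}

For $t\le11m$, use $2r^t(r^t-r^{t-1})\le3(r^t)^2+(r^{t-1})^2$. With the convention $E^0_j=0$, this gives
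\[
 Y_j^t\le3E_j^t+1.01E_j^{t-1}\le30\,\Psi^0_{j,-a}=30(1-\nu_{ja}).
\]
For $11m<t\le T$, substitute $r^t-r^{t-1}=\sum_s\gamma_sr^{t+s}+\varepsilon^t$ in $Y^t_j$. Coordinatewise, $2|r^tr^{t+s}|\le(r^t)^2+(r^{t+s})^2$ and $2r^t\varepsilon^t\le0.1(r^t)^2+10(\varepsilon^t)^2$. Also $\sum_bW^t_{jb}\le\Psi_j^{t-1}\le2$. By \eqref{eq:slow} and Lemma~\ref{lem:err},
\[
 Y_j^t\le\sum_s|\gamma_s|\big(E_j^t+1.01E_j^{t+s}\big)+0.1E_j^t+80\cdot16^{-m}(\mu^{t-11m})^2 .
\]
Sum these bounds over $t\le T$. There are three kinds of terms from the last display.
\begin{itemize}[nosep]
\item Each $E_j^{t'}$ with $t'\le T$ has total coefficient at most $0.35\cdot2.01+0.1<5/6$.
\item The terms with $T<t'\le T+9m$ contribute at most $0.35\cdot1.01\cdot9m\cdot6\,\Psi^T_{j,-a}\le20m\,\Psi^T_{j,-a}$, by \eqref{eq:slow}.
\item By \eqref{eq:act}, the activity terms contribute at most $5120N^316^{-m}(1+Z)$. This is at most $(1+Z)/(32N^3)$, because $16^m\ge N^{24}$ and $N^{18}\ge2^{18}>32\cdot5120$.
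\end{itemize}
Altogether,
\[
 \sum_{t\le T}Y_j^t\le\frac56\sum_{t\le T}E_j^t+330m(1-\nu_{ja})+20m\,\Psi^T_{j,-a}+\frac{1+Z}{32N^3}.
\]
We insert this in Lemma~\ref{lem:pot}, summed over $t\le T$. Since $330m\eta^2\le1/4$, we obtain
\begin{equation}\label{eq:key}
 \nu_{ja}f(\theta^T_{ja})+\frac34\Psi^T_{j,-a}+\frac{\eta^2}6\sum_{t\le T}E_j^t\ \le\ 1+\frac{1-\nu_{ja}}4+\frac{\eta^2(1+Z)}{32N^3}.
\end{equation}

First drop the two nonnegative potential terms and sum \eqref{eq:key} over the at most $N/2$ decision points, using any one action at each. This gives
\[
 \frac{\eta^2Z}6\le\frac{5N}8+\frac{\eta^2(1+Z)}{64N^2},\qquad\text{and hence}\qquad\eta^2(1+Z)\le8N .
\]
So the last term of \eqref{eq:key} is at most $1/(4N^2)$. This is at most $(1-\nu_{ja})/4$, since $j$ has another action, whose prior is at least $N^{-2}$. Therefore, for every $j$ and $a$,
\[
 \nu_{ja}f(\theta^T_{ja})+\frac34\Psi^T_{j,-a}\le1+\frac{1-\nu_{ja}}2 .
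\]
The left side is at least $\frac34\Psi^T_j$ and the right side is at most $3/2$. So $\Psi_j^T\le2$, which closes the induction. By convexity, the right side is also at most $\nu_{ja}^{-1/2}$. With $f(\theta)\ge e^{\theta/2}$ we conclude that $\theta_{ja}^T\le3\log(1/\nu_{ja})$. Finally, $\hat R^T_{ja}=c_j\theta_{ja}^T/\eta$.
\end{proof}

Lemmas~\ref{lem:dec} and~\ref{lem:prior} turn the theorem into bounds for the players, and Section~\ref{sec:eq} turns those into convergence rates.

\begin{corollary}\label{cor:main}
The following hold for all $T\ge1$.
\begin{enumerate}
\item In configuration (U) with the counting prior, every counterfactual regret is at most $(6/\eta)\log N=O(\sqrt P\log^2N)$, and
\[
 R_i^T\le\frac3\eta\big(1+\log|\cV_i|\big).
\]
Average play is a coarse correlated equilibrium up to error $O(\sqrt P\log N\max_i\log|\cV_i|/T)$. In a two-player zero-sum game, the average strategies have saddle-point gap
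\[
 O\Big(\frac{\log N\,\log(|\cV_1||\cV_2|)}T\Big).
\]
\item In configuration (U) with uniform priors, $\max_a\hat R^T_{ja}=O(\sqrt P\log N\log n_j)$ for every $j$.
\item In configuration (W) with uniform priors,
\[
 R_i^T=O\Big(\sqrt D\,\log N\,\max_{\tilde x\in\cV_i}\sum_{j\in\cJ_i}\tilde x_{p_j}\,c_j\log n_j\Big).
\]
\end{enumerate}
\end{corollary}

To illustrate item~3, suppose that, as in poker, the actions are public and follow a fixed betting tree, and the cards are dealt independently of the actions. A decision point is then a betting history $h$ together with the cards that the player has seen. We may take $c_j$ to be the probability of those cards, and these probabilities sum to one for each $h$. Hence $R_i^T=O(\sqrt D\log N\sum_h\log n_h)$, where $n_h$ is the number of actions at $h$. In comparison, $|\cV_i|\ge2^H$ if the player may hold $H$ different hands at a given first decision.

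\textbf{Observation.} \textit{The usual safeguard against arbitrary opponents~\citep{Syrgkanis15,Daskalakis21} can be added locally. Let a decision point switch permanently to regret matching if its regret ever exceeds the bound of Theorem~\ref{thm:main}. In self-play this never happens. Against any loss sequence, its regret exceeds that bound by at most $O(c_j\sqrt{n_jT})$.}

\section{Conclusions}

We showed that a purely local learner keeps every counterfactual regret polylogarithmic in the size of the game for all time, in general-sum games with any fixed number of players. This improves the $O(T^{-3/4})$ rate of stable-predictive CFR to $O(1/T)$, removes the restriction to two-player zero-sum games, and nearly matches the size dependence of the kernelized methods. The order $1/T$ cannot be improved for uniform averages, since any mass placed on a strictly dominated action in the first iteration stays in the average.

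One gap remains. The bound on a player's regret in item~1 of Corollary~\ref{cor:main} exceeds the bound of \citet{HaLuo26}, which is obtained outside CFR, by a factor $O(\log N)$. This factor is the interpolation order needed to overcome a sum over all decision points. We have neither removed it nor proved that local learners must pay it. We also did not optimize the constant in \eqref{eq:eta}, and we make no claim about performance in practice.

\begin{thebibliography}{99}\small
\bibitem[Abbadi et~al.(2026)]{Abbadi26} O.~Abbadi, R.~Laraki, and P.~Mertikopoulos. Constant regret in general games via higher-order optimism. arXiv:2609.04113, 2026.
\bibitem[Dagan et~al.(2026)]{Dagan26} Y.~Dagan, N.~Eisen, L.~Erez, and T.~Koren. Optimistic Hedge in general-sum games: Fundamental limits and regret bounds via temporal approximation. arXiv:2611.07078, 2026.
\bibitem[Daskalakis et~al.(2021)]{Daskalakis21} C.~Daskalakis, M.~Fishelson, and N.~Golowich. Near-optimal no-regret learning in general games. In \emph{NeurIPS}, 2021.
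\bibitem[Fan et~al.(2024)]{Fan24} Z.~Fan, C.~Kroer, and G.~Farina. On the optimality of dilated entropy and lower bounds for online learning in extensive-form games. arXiv:2410.23398, 2024.
\bibitem[Farina et~al.(2019a)]{Farina19Stable} G.~Farina, C.~Kroer, N.~Brown, and T.~Sandholm. Stable-predictive optimistic counterfactual regret minimization. arXiv:1902.04982, 2019.
\bibitem[Farina et~al.(2019b)]{Farina19Laminar} G.~Farina, C.~Kroer, and T.~Sandholm. Online convex optimization for sequential decision processes and extensive-form games. In \emph{AAAI}, 2019.
\bibitem[Farina et~al.(2019c)]{Farina19Dilated} G.~Farina, C.~Kroer, and T.~Sandholm. Optimistic regret minimization for extensive-form games via dilated distance-generating functions. In \emph{NeurIPS}, 2019.
\bibitem[Farina et~al.(2022)]{Farina22Kernel} G.~Farina, C.-W. Lee, H.~Luo, and C.~Kroer. Kernelized multiplicative weights for 0/1-polyhedral games: Bridging the gap between learning in extensive-form and normal-form games. In \emph{ICML}, 2022.
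\bibitem[Farina et~al.(2023)]{Farina23} G.~Farina, J.~Grand-Cl\'ement, C.~Kroer, C.-W. Lee, and H.~Luo. Regret matching$^+$: (In)stability and fast convergence in games. In \emph{NeurIPS}, 2023.
\bibitem[Gelfreich and Vieiro(2024)]{Gelfreich24} V.~Gelfreich and A.~Vieiro. On exponentially accurate approximation of a near the identity map by an autonomous flow. arXiv:2411.03188, 2024.
\bibitem[Ha(2026)]{Ha26} J.~Ha. A logarithmic regret bound for optimistic Hedge in general-sum games. arXiv:2609.19677, 2026.
\bibitem[Ha and Luo(2026)]{HaLuo26} J.~Ha and H.~Luo. Cautiously adaptive optimistic Hedge in general-sum games: Constant regret and (doubly) exponential improvement. arXiv:2611.41020, 2026.
\bibitem[Kazamaki(1994)]{Kazamaki94} N.~Kazamaki. \emph{Continuous Exponential Martingales and BMO}. Lecture Notes in Mathematics 1579, Springer, 1994.
\bibitem[Koolen and van Erven(2015)]{Koolen15} W.~M. Koolen and T.~van Erven. Second-order quantile methods for experts and combinatorial games. In \emph{COLT}, 2015.
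\bibitem[Liu et~al.(2026)]{Liu26} M.~Liu, G.~Farina, and A.~Ozdaglar. Constant individual regret in general games. arXiv:2608.31166, 2026.
\bibitem[Soleymani and Piliouras(2026)]{Soleymani26} A.~Soleymani and G.~Piliouras. Multiplicative optimism for constant regret in games. arXiv:2609.21976, 2026.
\bibitem[Soleymani et~al.(2025)]{Soleymani25} A.~Soleymani, G.~Piliouras, and G.~Farina. Faster rates for no-regret learning in general games via cautious optimism. In \emph{STOC}, 2025.
\bibitem[Syrgkanis et~al.(2015)]{Syrgkanis15} V.~Syrgkanis, A.~Agarwal, H.~Luo, and R.~E. Schapire. Fast convergence of regularized learning in games. In \emph{NIPS}, 2015.
\bibitem[Zhang et~al.(2025)]{Zhang25} B.~H. Zhang, I.~Anagnostides, and T.~Sandholm. Scale-invariant regret matching and online learning with optimal convergence: Bridging theory and practice in zero-sum games. arXiv:2510.04407, 2025.
\bibitem[Zinkevich et~al.(2007)]{Zinkevich07} M.~Zinkevich, M.~Johanson, M.~Bowling, and C.~Piccione. Regret minimization in games with incomplete information. In \emph{NIPS}, 2007.
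\end{thebibliography}

\appendix
\section{Properties of the Mixture Weights}\label{app:f}

We prove Lemma~\ref{lem:f}, using $\phi(\theta)=\int_0^1se^{s\theta}ds$ and $\phi'(\theta)=\int_0^1s^2e^{s\theta}ds$.

(a) The bound $f(\theta)\ge e^{\theta/2}$ is Jensen's inequality. The other claims follow by comparing integrands.

(b) For $s\in[0,1]$ and $|\delta|\le1$ we have $e^{s\delta}\le1+s\delta+s^2\delta^2\le1+s(\delta+\delta^2)$. Multiply by $e^{s\theta}$ and integrate.

(c) Comparing integrands gives $0<g\le1$. If $\theta\ge-1$, then $\phi(\theta)\ge\phi(-1)=1-2/e>1/4$, which suffices. If $\theta=-\zeta\le-1$, then $\phi(\theta)=\zeta^{-2}\int_0^\zeta se^{-s}ds\ge1/(4\zeta^2)$. Integration by parts gives $\zeta\phi'(\theta)=2\phi(\theta)-e^{-\zeta}$, so $g(\theta)\le2/\zeta$. Hence $g(\theta)^2\le4/\zeta^2\le16\phi(\theta)$.

(d) For $|\delta|\le1/4$ and $s\in[0,1]$ we have $|e^{s\delta}-1|\le s(e^{|\delta|}-1)\le1.14\,s|\delta|$. So $\phi(\theta+\delta)/\phi(\theta)=1+z$ with $|z|\le1.14\,g(\theta)|\delta|<0.3$. Then $|\log(1+z)|\le|z|/(1-|z|)\le2g(\theta)|\delta|$. \qed

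\section{The Interpolation Formula}\label{app:interp}

We prove Lemma~\ref{lem:interp}. Let $o_k=2k-1$ and $a_k=9o_k/2$. For $k=1,\dots,m$, the points $-\frac12\pm a_k$ are distinct integers of modulus at most $9m$. If $Q$ has degree at most $2m$, then
\[
 Q(-\tfrac12+s)-Q(-\tfrac12-s)=2s\,U(s^2)
\]
for a polynomial $U$ of degree at most $m-1$. Lagrange interpolation of $U$ at $a_1^2,\dots,a_m^2$ gives
\[
 Q(0)-Q(-1)=U(\tfrac14)=\sum_{k=1}^m\Lambda_k\,\frac{Q(-\frac12+a_k)-Q(-\frac12-a_k)}{2a_k},\qquad
 \Lambda_k=\prod_{l\le m,\ l\ne k}\frac{a_l^2-\frac14}{a_l^2-a_k^2}.
\]
This defines the $\gamma_s$, and $\sum_s|\gamma_s|=\sum_k|\Lambda_k|/a_k$. Next,
\[
 |\Lambda_k|\le\prod_{l\le m,\ l\ne k}\Big|1-\frac{o_k^2}{o_l^2}\Big|^{-1}\le\prod_{l\ge1,\ l\ne k}\Big|1-\frac{o_k^2}{o_l^2}\Big|^{-1}=\frac4{\pi o_k}.
\]
The second inequality holds because the factors with $l>m$ exceed one. The equality follows by differentiating $\cos(\pi s/2)=\prod_{l\ge1}(1-s^2/o_l^2)$ at $s=o_k$. Therefore
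\[
 \sum_s|\gamma_s|\le\frac8{9\pi}\sum_{k\ge1}\frac1{o_k^2}=\frac\pi9<0.35 .
\]
This proves the lemma. \qed

\end{document}
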